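\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\def\F{\mathbf F}
\def\A{\mathbf A}
\def\P{\mathbf P}
\def\Ql{\overline{\mathbf Q}_\ell}
\def\m{\mathfrak m}
\def\e{\varepsilon}
\def\Cal{\mathcal}
\def\ord{\operatorname{ord}}
\def\Sym{\operatorname{Sym}}

\begin{document}

\title[Prime polynomials in short progressions]
{Prime polynomials in short progressions to an arbitrary modulus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the expected asymptotic formula for primes, and for prime $k$-tuples,
of degree $n$ in any arithmetic progression of $\F_q[t]$ of length at least
$q^{\theta n}$, provided that $q\geq 2^{8000k^2/\theta}$.
The modulus and the characteristic are arbitrary.
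\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and motivation}

Let $\F_q$ be a finite field of characteristic $p$. Let $a_1,\dots,a_k\in\F_q[t]$
be distinct polynomials of degree $n$, let $M$ be a monic polynomial prime to all
of them, and let $1\leq h\leq n-\deg M$. The prime counting function of these data is
$$
\pi(a,M,h)=\#\{g\in \F_q[t]\mid \deg g<h,\
a_1+Mg,\dots,a_k+Mg\text{ are irreducible}\}.
$$
For $k=1$ it counts primes in a residue class if $h=n-\deg M$, and primes in a short
interval if $M=1$. For a monic prime $P$, we set $|P|=q^{\deg P}$ and write $\omega(P)$
for the number of classes $g$ modulo $P$ such that $P\mid\prod_i(a_i+Mg)$.
The heuristic of Hardy and Littlewood predicts
\begin{equation}\label{expected}
\pi(a,M,h)\sim \mathfrak S\,\frac{q^h}{n^k},\qquad
\mathfrak S=\prod_P\frac{1-\omega(P)/|P|}{(1-1/|P|)^k}.
\end{equation}
For $k=1$ we have $\mathfrak S=\prod_{P\mid M}(1-1/|P|)^{-1}$.
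One expects (\ref{expected}) to hold uniformly in the range $h\geq\theta n$, for any
$\theta>0$. For residue classes this says that primes have level of distribution $1$
to each individual modulus, as in the conjectures of Montgomery and, on average,
of Elliott and Halberstam.

The Riemann hypothesis for curves gives the case $k=1$, $\theta>1/2$ (\cite{H}, \cite{R}).
The limit $q\to\infty$ with $n$ fixed is treated in \cite{BBR} and \cite{BB}.
Following a geometric method of Hast and Matei \cite{HM}, Sawin \cite{S1} proved
a vanishing theorem for the cohomology attached to short intervals. He raised the
problem of extending it to arithmetic progressions. In \cite{S2} he obtained a level of
distribution tending to $1$ as $q$ grows, when $M$ is squarefree.
For a general $M$, the best result known to us is a level slightly larger than $1/2$
for suitable $q$, due to Bagshaw \cite{B} and based on work of Sawin and Shusterman.
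Pairs of primes with a given difference were counted by Sawin and Shusterman \cite{SS1}
for $q$ a large power of an odd prime, and by Gou, Wang and Xu \cite{GWX} for odd
$q>10^{200}$.

The following theorem gives (\ref{expected}) for every modulus and every characteristic.

\begin{theorem}[Main Theorem, see Theorem \ref{vanishing} and Proposition \ref{counting}]
\label{main}
Let $k\geq 1$, $0<\theta\leq 1$ and $q\geq 2^{8000k^2/\theta}$.
For all $a_1,\dots,a_k,M,h$ as above with $h\geq \theta n$, we have
\begin{align*}
\bigl|n^k\pi(a,M,h)-\mathfrak S q^h\bigr|&\leq q^{h-h/(400k)+1},\\
\Bigl|\sum_{\deg g<h}\mu(a_1+Mg)\cdots\mu(a_k+Mg)\Bigr|&\leq q^{h-h/(400k)+1}.
\end{align*}
Here $\mu$ is the M\"obius function.
\end{theorem}

Thus for $q>2^{8000}$, primes have level of distribution $1-8000/\log_2q$ to every modulus.
For example, if $q\geq 2^{8000/\theta}$, then each invertible class modulo $M$ contains a prime
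of degree $n$ as soon as $n-\deg M\geq\max(\theta n,401)$.
We prove nothing for small $q$, and we do not obtain the conjectured square-root error term.

In the proof, we compactify the progression by a projective space and study the boundary
with Artin's vanishing theorem, as is done for short character sums in \cite{SS2}.
At the boundary, roots of $a_i+Mg$ collide at the zeros of $M$. A zero whose multiplicity
is divisible by $p$ produces wild ramification, and there may be many more than $h$ such zeros.
We compute this ramification exactly (Proposition \ref{type 12}) and show that its phase
has no stationary point on a general linear subspace of dimension proportional to $h$
(Proposition \ref{choice of H}). A Lefschetz argument reduces the problem to this subspace.

\section{Recall of results on $\ell$-adic cohomology}

We set $K=\overline{\F}_q$ and fix a prime $\ell\neq p$, an isomorphism
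$\Ql\simeq\mathbf C$ and a nontrivial character $\psi$ of $\F_p$.
Sheaves and complexes are constructible with coefficients in $\Ql$.
Cohomology is taken over $K$, and Tate twists are omitted.
The Artin--Schreier sheaf of a function $f$ is denoted by $\Cal L_\psi(f)$.
It satisfies $\Cal L_\psi(f^p)\simeq \Cal L_\psi(f)$.

We say that a complex $\Cal G$ has depth $\geq d$ if $\Cal G[d]\in{}^pD^{\geq 0}$ for
the middle perversity. Verdier duality is denoted by $\mathbf D$.

\begin{proposition}[{\cite[4.0, 4.1.2, 4.1.3, 4.2.4]{BBD}}]\label{depth}
\begin{enumerate}
\item If $\Cal F$ is a sheaf on a variety of dimension $\leq d$, then
$(\mathbf D\Cal F)[-2d]$ has depth $\geq d$.
\item If the fibers of $f$ have dimension $\leq d$, then $Rf_*$ lowers depth by at most $d$.
\item Restriction to the zero locus of a section of a line bundle lowers depth by at most $1$.
\item If $U$ is affine and $\Cal G$ has depth $\geq d$, then $H^i_c(U,\Cal G)=0$ for $i<d$.
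\end{enumerate}
\end{proposition}

For a sheaf $\Cal F$ on a smooth variety, we set $\Cal F^\vee=R\Cal Hom(\Cal F,\Ql)$.
This complex lies in degrees $\geq 0$. Its formation commutes with smooth pull back,
with extension of the base field, and with external products over a field.

By a germ, we mean a smooth $\A^1$-scheme $Y$ with a closed point $y$ over $0$, considered
up to \'etale neighborhoods of $y$. Let $S$ be the strict localization of $\A^1$ at $0$,
and $\overline\eta$ its geometric generic point. The Milnor fiber
$Y_{(y)}\times_S\overline\eta$ is irreducible. For a complex $\Cal N$ on the part of $Y$
over $\A^1-\{0\}$, we set
$$
\Psi(Y,\Cal N)=R\Gamma(Y_{(y)}\times_S\overline\eta,\Cal N).
$$
This is the stalk of the nearby cycles. It does not change if we adjoin a root of
the coordinate of $\A^1$.

\begin{proposition}[{\cite[XIII]{DK}, \cite[4.7]{I}}]\label{nearby}
\begin{enumerate}
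\item If $f:X\to Y$ is a smooth morphism of germs, then $\Psi(X,f^*\Cal N)=\Psi(Y,\Cal N)$.
\item We have $\Psi(Y\times_{\A^1}Y',\Cal N\boxtimes\Cal N')=\Psi(Y,\Cal N)\otimes\Psi(Y',\Cal N')$.
\item Let $j$ be the inclusion of the part of $Y$ over $\A^1-\{0\}$. Then $(Rj_*\Cal N)_y$ is
the cohomology of the inertia group with coefficients in $\Psi(Y,\Cal N)$.
In particular, it lies in degrees $\geq s$ if $\Psi(Y,\Cal N)$ does.
\end{enumerate}
\end{proposition}

\begin{proposition}[{\cite[3.3.4]{D}, \cite[Theorem 12]{K}}]\label{weights}
Let $U$ be a variety over $\F_q$.
\begin{enumerate}
\item If $\Cal L$ is a lisse sheaf on $U$ with finite monodromy, then the Frobenius
eigenvalues on $H^i_c(U,\Cal L)$ have absolute value at most $q^{i/2}$.
\item If $U\subset\A^m$ is defined by $r$ equations of degree $\leq d$, and $\deg f\leq d$, then
$\sum_i\dim H^i_c(U,\Cal L_\psi(f))\leq 3(d+2)^{m+r}$.
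\end{enumerate}
\end{proposition}

\section{The family of divisors of a progression}

\subsection{The variety $Z$}
Let $V=H^0(\P^1_K,\Cal O(h-1))$ be the space of polynomials of degree $<h$.
For an effective divisor $E$ on $\P^1$, the subspace of sections vanishing on $E$ is
denoted by $V(-E)$. We often use interpolation: the restriction of $V$ to $E$ is surjective
if $\deg E\leq h$. On the projective space $\P^h$ with coordinates $(g:\e)$, $g\in V$, we set
$$
\Phi_i=Mg+\e a_i\in H^0(\P^1,\Cal O(n)).
$$
For $\e=0$, the divisor of $\Phi_i$ is $\m+\operatorname{div}(g)$, where
$$
\m=\sum_ce_c[c],\qquad e_c=\ord_cM\ \ (c\in K),\qquad e_\infty=n+1-h-\deg M .
$$

Let $r=(r_1,\dots,r_k)$ with $0\leq r_i\leq n$, and set $|r|=\sum r_i$.
Let $Z$ be the variety of tuples $((g:\e),d_1,\dots,d_k)$, where
$d_i\in\Sym^{r_i}\P^1=\P^{r_i}$ is contained in the divisor of $\Phi_i$.
It is finite over $\P^h$. Let $j:Z^\circ\to Z$ be the open set where $\e\neq 0$
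and each $d_i$ is reduced. There we regard $d_i$ as a monic polynomial.
Let $\Cal L$ be the tensor product of the sign local systems of the roots of
$d_1,\dots,d_k$. Its trace function is $(-1)^{|r|}\prod_i\mu(d_i)$. We set
$$
\Cal G=(\mathbf Dj_!\Cal L)[-2h]=Rj_*(\mathbf D\Cal L)[-2h].
$$
This complex has depth $\geq h$, and $H^i(Z,\Cal G)$ is dual to $H_c^{2h-i}(Z^\circ,\Cal L)$.

Let $D$ be a finite flat scheme over some base. On the relative Hilbert scheme of length
$l$ subschemes of $D$, we take the sign local system on the locus of \'etale subschemes and extend it by zero.
Its direct image to the base is denoted by $\Cal K(D,l)$. This sheaf depends only on the
isomorphism class of $D$, and commutes with base change. Where $D$ is \'etale, it is the $l$-th
exterior power of the permutation sheaf of $D$.

\begin{lemma}\label{clean}
Let $D$ be the universal divisor over $\Sym^m\A^1$, and let $2\leq l\leq m$.
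The stalk of $\Cal K(D,l)^\vee$ at a point $m[c]$ is zero.
\end{lemma}
\begin{proof}
The sheaf $\Cal K(D,l)$ is the part of the direct image of $\Ql$ under
$\A^m\to\Sym^m\A^1$ on which $S_l\times S_{m-l}$ acts by
$\operatorname{sgn}\boxtimes 1$. This map is finite between smooth varieties of the same
dimension, so $\Cal K(D,l)^\vee\simeq\Cal K(D,l)$. The fiber over $m[c]$ is one point,
and the group acts trivially on the stalk there.
\end{proof}

\subsection{Types of points}
At $c\in\P^1(K)$ we use the local coordinate $x=t-c$, or $x=1/t$ if $c=\infty$.
The local expression of $g\in V$ is $g_c(x)=g(c+x)$, or $g_\infty(x)=x^{h-1}g(1/x)$.
For $c\in\m$, we write
$$
Mg/a_i=x^{e_c}u_{i,c}(x),\qquad u_{i,c}=b_{i,c}\,g_c,\qquad
w_{i,c}=e_cu_{i,c}+xu_{i,c}'.
$$
Here $b_{i,c}(x)$ is a rational function which is a unit at $x=0$ and does not depend on $g$.

Suppose that $c\in\m$ and $p\mid e_c$. Let $Q_c$ be the largest power of $p$ dividing $e_c$, and set
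$$
\nu_c=\frac{e_c}{Q_c}(Q_c-1),\qquad
B_c=\{b_{i,c}'(0)/b_{i,c}(0)\mid 1\leq i\leq k\}.
$$
The number $\nu_c$ is prime to $p$. For $\beta\in B_c$, we define a linear form
$\lambda_{c,\beta}$ and an algebraic function $v_{c,\beta}$ on $V$ by
$$
\lambda_{c,\beta}=g_c'(0)+\beta g_c(0),\qquad
v_{c,\beta}^{\nu_c}=g_c(0)^{e_c+1}/\lambda_{c,\beta}^{e_c}.
$$
For $\alpha_c=(\alpha_{c,\beta})\in K^{B_c}$, we set
$\varphi_c=\sum_\beta\alpha_{c,\beta}v_{c,\beta}$. Since $p\mid e_c$, we have
\begin{equation}\label{differential}
d\varphi_c=\nu_c^{-1}\varphi_c\,\frac{dg_c(0)}{g_c(0)}.
\end{equation}
We fix a finite field $\F\subset K$ which contains $\F_{Q_c}$ and all the $\nu_c$-th roots
of the elements of $\F_p^\times b_{i,c}(0)$, for all such $c$ and all $i$.

\begin{definition}
Let $g\in V-\{0\}$. A point $c$ of $\m+\operatorname{div}(g)$ has one of the following types.
\begin{enumerate}
\item (type 1, tame point) Either $c\notin\m$ and $c$ is a simple zero of $g$,
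or $c\in\m$, $p\nmid e_c$ and $g_c(0)\neq 0$.
\item (type 2, wild point) We have $c\in\m$ and $p\mid e_c$, the numbers $g_c(0)$ and
$\lambda_{c,\beta}$ $(\beta\in B_c)$ are nonzero, and $\varphi_c\neq 0$ for all nonzero
$\alpha_c\in\F^{B_c}$ and all choices of the roots $v_{c,\beta}$.
\item (type 3, degenerate point) Any other point of $\m$.
We set $\rho_{i,c}=\ord_{x=0}w_{i,c}$.
\item (type 4, multiple point) We have $c\notin\m$ and $m_c=\ord_cg\geq 2$.
\end{enumerate}
If all $\rho_{i,c}$ are finite, we set
$$
E(g)=\sum_{c\ \text{of type 3}}\Bigl(1+2\sum_i\rho_{i,c}\Bigr)[c]
+\sum_{c\ \text{of type 4}}km_c[c].
$$
\end{definition}

\begin{lemma}\label{hyperplanes}
For each $c\in\m$, there are finitely many nonzero linear forms in $g_c(0),g'_c(0)$
such that one of them vanishes whenever $c$ is of type 3.
\end{lemma}
\begin{proof}
Only the condition $\varphi_c=0$ needs an argument. With $\xi=g'_c(0)/g_c(0)$, it reads
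$\sum_\beta\alpha_{c,\beta}(\xi+\beta)^{-e_c/\nu_c}=0$. If $\alpha_{c,\beta}\neq 0$, then every
branch of the left hand side has a pole at $\xi=-\beta$. So there are finitely many solutions $\xi$
for each $\alpha_c\neq 0$, and $\F^{B_c}$ is finite.
\end{proof}

\subsection{Localization at the boundary}\label{localization}
We fix a closed point $z=((g^0:0),d_1,\dots,d_k)$ of $Z$. Until the end of \S\ref{local 34},
types are taken with respect to $g^0$. Let $N\geq 1$ be divisible by $e_c$ for all $c\in\m$,
and by $e_c(Q_c-1)$ when $p\mid e_c$. We set $\e=\varpi^N$.
Let $X$ be the germ of $V\times\A^1=\{(g,\varpi)\}$ at $(g^0,0)$, and let $B$ be its strictly
henselian local ring. Over $B$, the divisor of $\Phi_i$ is a disjoint union of finite flat local
schemes $D_{i,c}$, indexed by the points $c$ of $\m+\operatorname{div}(g^0)$. We set
$$
\Cal K_c=\bigotimes_{i=1}^k\Cal K(D_{i,c},\ord_cd_i).
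$$

\begin{lemma}\label{stalk}
If $\Psi(X,(\bigotimes_c\Cal K_c)^\vee)$ lies in degrees $\geq s$, then so does $\Cal G_z$.
\end{lemma}
\begin{proof}
\'Etale locally on $\P^h$, the component of $Z$ through $z$ is the fiber product of the Hilbert
schemes of the local pieces of the divisors of the $\Phi_i$. On $\e\neq 0$, the direct image of
$j_!\Cal L$ from this component therefore pulls back to $\bigotimes_c\Cal K_c$.
Duality commutes with finite direct images, and the map from the punctured affine cone to $\P^h$
is smooth. Since $\Cal G$ is the total direct image of its restriction to $\e\neq 0$,
the lemma follows from Proposition \ref{nearby} (3).
\end{proof}

\subsection{Local structure for type 1 and type 2}

\begin{proposition}\label{type 12}
Over $B[1/\varpi]$, the following statements hold.
\begin{enumerate}
\item If $c$ is of type 1, then $\Cal K_c$ is constant.
\item Let $c$ be of type 2, and choose roots $v_{c,\beta}\in B$. Then $\Cal K_c$ is a direct sum
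of sheaves $\Cal L_\psi(\varphi_c\,\varpi^{-N/\nu_c})$ with $\alpha_c\in\F^{B_c}$.
\end{enumerate}
\end{proposition}
\begin{proof}
We fix $i$ and drop the indices $i,c$. If $c\notin\m$, then $D$ has degree one.
If $c\in\m$, then $D$ is defined near $x=0$ by
\begin{equation}\label{local equation}
x^eu(x)=-\e,\qquad u(x)=u_0+u_1x+\cdots.
\end{equation}

(1) We put $x=\varpi^{N/e}y$. Since $p\nmid e$ and $u_0$ is a unit, Hensel's lemma gives
$e$ solutions $y\in B$ with distinct residues. So $D$ splits over $B[1/\varpi]$.

(2) Here $u_0=b(0)g_c(0)$ and $u_1=b(0)\lambda_{c,\beta}$ are units, where $\beta=b'(0)/b(0)$.
The derivative of $x^eu(x)$ is $x^eu'(x)$, so $D$ is \'etale over $B[1/\varpi]$.
To compute its monodromy, we may replace $B$ by its perfection $B'$.
We write $e=Qe'$. There are $e'$ elements $x_0\in B'$ with $u_0x_0^e=-\e$.
For each of them, we choose $\gamma\in B'$ such that
$$
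\gamma^{Q-1}=\delta,\qquad\text{where }\ \delta=-u_1x_0/(e'u_0).
$$
We put $x=x_0(1+\zeta)$. Since $(1+\zeta)^e=(1+\zeta^Q)^{e'}$, equation (\ref{local equation}) becomes
\begin{equation}\label{truncated}
\zeta^Q-\delta\zeta-\delta=R(\zeta),
\end{equation}
where $R$ lies in the ideal $(\zeta^Q,\delta)^2$ of the localization of $B'[\zeta]$ at the closed
point $\zeta=0$.

Let $\zeta_0$ be a root of the left hand side in an algebraic closure of the fraction field of $B$.
The ring $B'[\zeta_0]$ is local and strictly henselian, and $\zeta_0,\gamma$ lie in its maximal ideal.
We put $\zeta=\zeta_0+\gamma y$. The left hand side of (\ref{truncated}) becomes $\gamma^Q(y^Q-y)$, and
$\zeta^Q=\delta(1+\zeta_0+\gamma y^Q)$. Hence $R=\delta^2R_1(y)$, where $R_1$ is constant modulo
the maximal ideal. The equation is now
$$
y^Q-y=\gamma^{Q-2}R_1(y).
$$
Its reduction has the form $y^Q-y=\text{const.}$, also when $Q=2$. By Hensel's lemma it has $Q$
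solutions in $B'[\zeta_0]$. As $x_0$ varies, we obtain all the $e$ points of $D$.

We have $(\zeta_0/\gamma)^Q-\zeta_0/\gamma=1/\gamma$. Therefore $D$ is split by the compositum of
the $\F_Q$-coverings $y^Q-y=1/\gamma$, one for each $x_0$. The characters of such a covering are
$\Cal L_\psi(\alpha/\gamma)\simeq\Cal L_\psi(\alpha\gamma^{-Q})$ with $\alpha\in\F_Q$. Moreover
$$
(\gamma^{-Q})^{\nu}=\delta^{-e}=-(-e')^e\,\frac{u_0^{e+1}}{u_1^e\,\e}
=-(-e')^e\,b(0)\,\frac{v_{c,\beta}^\nu}{\varpi^N}.
$$
Thus $\gamma^{-Q}\in\F\cdot v_{c,\beta}\,\varpi^{-N/\nu}$.
Now let $i$ vary. The lisse sheaf $\Cal K_c$ is split by the compositum of all these abelian coverings.
So it is a direct sum of products of the above characters.
\end{proof}

\subsection{Local structure for type 3 and type 4}\label{local 34}
We assume that $E=E(g^0)$ is defined and that $\deg E\leq h-2$. For each $c$ of type 3 or type 4,
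we define a pointed $\A^1$-scheme $Y_c$ and a morphism $X\to Y_c$.

If $c$ is of type 3, then by Hensel's lemma $w_{i,c}$ is the product of a unit and a monic polynomial
$W_i\in B[x]$ which reduces to $x^{\rho_{i,c}}$. We set $F_c=x\prod_iW_i^2$.
Let $Y_c$ be the space of tuples $(\varpi,W_1,\dots,W_k,\overline g)$, where $W_i$ is monic and close to
$x^{\rho_{i,c}}$, and $\overline g$ is a class modulo $F_c$ with $w_{i,c}(\overline g)\equiv 0\pmod{W_i}$
for all $i$. This condition makes sense since $W_i^2$ divides $F_c$.

If $c$ is of type 4, then $D_{i,c}$ is defined by a monic polynomial $W_i\in B[x]$ of degree $m_c$.
We set $F_c=\prod_iW_i$ and define $Y_c$ in the same way, with the conditions
$M\overline g+\e a_i\equiv 0\pmod{W_i}$.

In both cases, the morphism $X\to Y_c$ is given by the $W_i$ and the class of $g_c$.
Let $Y$ be the fiber product of all the $Y_c$ over $\A^1$.

\begin{proposition}\label{type 34}
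\begin{enumerate}
\item The morphisms $X\to Y_c$ and $X\to Y$ are smooth. In particular, $Y_c$ and $Y$ are germs.
The tangent space of the fiber of $X\to Y$ at the base point is $V(-E)$.
\item The sheaf $\Cal K_c$ is the pull back of a sheaf $\Cal N_c$ on $Y_c$.
\item Suppose that $c$ is of type 4, that $\ord_cd_1\geq 2$, and that $a_i(c)\neq a_1(c)$ for $i\geq 2$.
Then $\Psi(Y_c,\Cal N_c^\vee)$ lies in degrees $\geq 1$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) Consider the space of points $(g,\varpi)$ together with factors $W_i$ as above for every $c$.
It is \'etale over $V\times\A^1$ at the base point, so it represents the germ $X$.
Its fiber over a point of $Y$ consists of the $g\in V$ with prescribed classes modulo the $F_c$.
The divisors of the $F_c$ are disjoint, and their sum is $E$ at the base point.
By interpolation, this space is an affine bundle over $Y$. The same argument applies to a single $Y_c$.

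(2) For type 4, the scheme $D_{i,c}$ is a pull back by definition. For type 3, we use Newton's method
as in the classical proofs of finite determinacy. We choose a section of $X\to Y_c$ through the base point.
Let $\widetilde g\in V\otimes B$ be the pull back of $g$ by the composite $X\to Y_c\to X$.
Then $\widetilde g$ reduces to $g^0$, and $\widetilde g_c\equiv g_c\pmod{F_c}$.
It is enough to show that $g$ and $\widetilde g$ define isomorphic $B$-schemes $D_{i,c}$.

We drop the indices. Let $O$ and $\widetilde O$ be the finite local $B$-algebras defined by
$x^eu=-\e$ and $x^e\widetilde u=-\e$. We have $\widetilde u=u+xw^2f$ with $f$ regular at the closed point.
Taylor expansion gives
$$
(1+wy)^e\,u(x(1+wy))-\widetilde u(x)=w^2\bigl(-xf+y+y^2f_1(y)\bigr),
$$
with $f_1$ regular at the closed point $y=0$. By Hensel's lemma, the last factor has a zero $y$ in the
maximal ideal of $\widetilde O$. Then $x\mapsto x(1+wy)$ defines a homomorphism $O\to\widetilde O$.
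It is surjective by Nakayama's lemma. Both algebras are free of the same rank, so it is an isomorphism.

(3) By (1) and (2), the group $H^0\Psi(Y_c,\Cal N_c^\vee)$ consists of the homomorphisms
$\Cal K_c\to\Ql$ on the Milnor fiber of $X$. This fiber is irreducible, and such a homomorphism is determined
at its generic point. So it is enough to find one point of the Milnor fiber where the stalk of
$\Cal K_c^\vee$ is zero.

Let $m=m_c$. The condition $(t-c)^m\mid\Phi_1$ defines a linear space of pairs $(g,\e)$ which contains $(g^0,0)$.
At its generic point we have $\e\neq 0$, and $\Phi_i(c)=\e(a_i(c)-a_1(c))\neq 0$ for $i\geq 2$.
For a given $c'\notin\m\cup\{c\}$, a double zero of $\Phi_i$ at $c'$ imposes two further independent
conditions, since $m+2\leq h$. Hence at the generic point, $\Phi_i$ has no multiple zero outside $\m$ for $i\geq 2$.

We lift this generic point to the Milnor fiber. There $D_{1,c}=m[c]$, and $D_{i,c}$ is \'etale for $i\geq 2$.
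The morphism $(\varpi,W_1):X\to\A^1\times\Sym^m\A^1$ is smooth, by interpolation as in (1).
So the stalk of $\Cal K_c^\vee$ at this point is zero by Lemma \ref{clean}.
\end{proof}

\subsection{Definition of $H$ and its properties}

\begin{proposition}\label{choice of H}
Let $L\geq 1$ and $30kL\leq h$. There is a linear subspace $H\subset\P(V)$ of dimension $L$
such that every $g\in H$ has the following properties.
\begin{enumerate}
\item The divisor $E(g)$ is defined, and $\deg E(g)\leq 11kL$.
\item Let $I$ be a nonempty set of points of type 2 with a common value of $\nu_c$.
For all nonzero $\alpha_c\in\F^{B_c}$ $(c\in I)$ and all choices of roots, the linear form
\begin{equation}\label{linear form}
\dot g\mapsto\sum_{c\in I}\varphi_c(g)\,\frac{\dot g_c(0)}{g_c(0)}
\end{equation}
is not identically zero on $V(-E(g))$.
\end{enumerate}
\end{proposition}
\begin{proof}
We show that the properties hold outside finitely many constructible subsets of codimension $>L$ in $\P(V)$.
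A general $H$ does not meet these subsets.

(1) By Lemma \ref{hyperplanes} and interpolation, $L+1$ points of type 3 impose $L+1$ independent linear
conditions. So we may assume that there are at most $L$ such points.

For each of them, we set $\rho_c=\max_i\rho_{i,c}$ and choose an $i$ attaining the maximum.
If $u_{i,c}=\sum u_lx^l$, then $w_{i,c}=\sum(e_c+l)u_lx^l$.
Thus for every integer $l$ with $2\leq l\leq\rho_c$, at least $\lfloor l/2\rfloor\geq l/3$ of
$u_0,\dots,u_{l-1}$ vanish. Suppose that $\sum_{\rho_c\geq 2}\rho_c>3L$. We can choose integers $l_c$,
each equal to $0$ or between $2$ and $\rho_c$, such that $3L<\sum l_c\leq 3L+2$.
By interpolation, $g$ then satisfies more than $L$ independent linear conditions from a finite list.
So we may assume that $\sum\rho_c\leq 3L+L$.

The set of $g$ with $\sum(m_c-1)>L$ has codimension $>L$, as we see by counting distinct zeros.
So we may assume that $\sum m_c\leq 2L$. Then $\deg E(g)\leq L+8kL+2kL\leq 11kL$.

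(2) We set $b=11kL$, and fix $I$ and $(\alpha_c)$ among finitely many possibilities.
Let $\Sigma$ be the set of $g$ such that all the points of $I$ are of type 2 and (\ref{linear form}) vanishes
on $V(-E)$, for some choice of roots and some effective divisor $E$ of degree $\leq b$ disjoint from $I$.
This set is constructible. It is stable under scaling, since the $\varphi_c$ are homogeneous of the same degree.
If $\#I+b\leq h$, then $\Sigma$ is empty by interpolation, because $\varphi_c(g)\neq 0$.

Assume that $\#I>h-b$, and that $\Sigma$ contains an irreducible locally closed subset $\Sigma_0$ of codimension
$\leq L$. We set $\tau=L+b+1$. Our assumption on $h$ gives
$$
\tau\leq\#I,\qquad 2(L+\tau+1)\leq h,\qquad b+L+\tau\leq h-1 .
$$
We choose $J\subset I$ with $\#J=\tau$, and for each $c\in J$ we choose $\beta_c$ with $\alpha_{c,\beta_c}\neq 0$.
The equations $\lambda_{c,\beta_c}=0$ $(c\in J)$ cut out of the closure of $\Sigma_0$ a nonempty set whose
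components have codimension $\leq L+\tau$. Let $g^*$ be a general point of one component.

Let $J_1\supset J$ be the set of $c\in I$ such that $g_c(0)$ or some $\lambda_{c,\beta}$ vanishes at $g^*$.
Let $J_0$ be the set of $c\in J$ with $g_c^*(0)=0$. These sets give $\#J_1+\#J_0$ linear forms vanishing on the
component, and any $L+\tau+1$ of them are independent by interpolation. Therefore
$$
\#J_1\leq L+\tau,\qquad\#J_0\leq L.
$$

We take a discrete valuation ring $O$ and an element $g\in V\otimes O$ which lies generically in $\Sigma_0$ and
reduces to $g^*$. After a finite extension of $O$, the roots $v_{c,\beta}$ and the divisor $E$ are defined over
its fraction field. Let $E^*$ be the specialization of $E$. Since $\tau>L+b$, there is a point $c_0\in J$ outside
$J_0$ and $E^*$. Let $\dot g\in V\otimes O$ be the product of a primitive equation of $E$, of linear forms
vanishing at the points of $J_1-\{c_0\}$, and of a power of a linear form not vanishing at $c_0$.
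Then $\dot g$ vanishes on $E$, and $\dot g_{c_0}(0)$ is a unit.

In (\ref{linear form}), the terms with $c\notin J_1$ lie in $O$, and the terms with $c\in J_1-\{c_0\}$ are zero.
At $c_0$, the elements $g_{c_0}(0)$ and $\lambda_{c_0,\beta}$ $(\beta\neq\beta_{c_0})$ are units, while
$\lambda_{c_0,\beta_{c_0}}$ lies in the maximal ideal. So the term with $c=c_0$ has a pole.
Hence the sum is not zero, which contradicts $\Sigma_0\subset\Sigma$.
\end{proof}

\section{Vanishing of cohomology}

\subsection{Main theorem}
The following theorem holds for all $q$, and its range does not depend on $n$.

\begin{theorem}\label{vanishing}
Suppose that $\max_ir_i\geq h/k$, and set $s=\lfloor h/(90k)\rfloor$. Then
$$
H_c^i(Z^\circ,\Cal L)=0\quad\text{for } i>2h-s.
$$
\end{theorem}

We may assume that $r_1\geq h/k$ and $s\geq 1$. We set $L=3s$, take $H$ as in Proposition \ref{choice of H},
and regard it as a subspace of the hyperplane $\e=0$ in $\P^h$. We choose distinct points $t_1,\dots,t_s\in K$
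which are not roots of $M\prod_{i\geq 2}(a_i-a_1)$, and set
$$
T=\{((g:\e),d_1,\dots,d_k)\in Z\mid (g:\e)\in H,\ d_1\geq 2[t_1]+\dots+2[t_s]\}.
$$

\subsubsection{Restriction to $T$}

\begin{lemma}\label{restriction}
The map $H^i(Z,\Cal G)\to H^i(T,\Cal G)$ is injective for $i<s$.
\end{lemma}
\begin{proof}
Let $f:Z\to\P^{r_1}$ be given by $d_1$. There is a chain $Z=T_0\supset T_1\supset\dots\supset T$ in which the
first $2s$ steps are cut out by hyperplanes of $\P^{r_1}$, and the other $h-L$ steps by hyperplanes of $\P^h$.
It is enough to show that $H_c^i(T_l-T_{l+1},\Cal G)=0$ for all $l$ and all $i<s$.

On $Z^\circ$ the polynomial $d_1$ is prime to $M$, so it determines $g/\e$ modulo $d_1$.
The fibers of $f\circ j$ therefore have dimension at most $\max(0,h-r_1)$.
By Proposition \ref{depth}, $Rf_*\Cal G$ has depth $\geq\min(h,r_1)\geq 3s$.
Its restriction to a linear subspace of codimension $l<2s$ has depth $>s$.
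For $l<2s$, the set $T_l-T_{l+1}$ is the preimage of the complement of a hyperplane in such a subspace.
Proper base change and Proposition \ref{depth} (4) give the required vanishing.

For $l\geq 2s$, the set $T_l-T_{l+1}$ is affine, since $Z$ is finite over $\P^h$.
The restriction of $\Cal G$ to it has depth $\geq h-l>L-2s=s$, and we apply Proposition \ref{depth} (4) again.
\end{proof}

\subsubsection{The stalks on $T$}

\begin{lemma}\label{stalks on T}
For every closed point $z\in T$, the stalk $\Cal G_z$ lies in degrees $\geq s$.
\end{lemma}
\begin{proof}
We use the notation of \S\ref{localization}--\S\ref{local 34}. By Proposition \ref{choice of H} (1),
we have $\deg E\leq h-2$. Let $\Cal N$ be the external product of the sheaves $\Cal N_c$ on $Y$.
By Proposition \ref{nearby} (2),
$$
\Psi(Y,\Cal N^\vee)=\bigotimes_{c\ \text{of type 3 or 4}}\Psi(Y_c,\Cal N_c^\vee).
$$
Each factor lies in degrees $\geq 0$. The points $t_1,\dots,t_s$ satisfy the hypotheses of
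Proposition \ref{type 34} (3). So $\Psi(Y,\Cal N^\vee)$ lies in degrees $\geq s$.

By Propositions \ref{type 12} and \ref{type 34}, the complex $(\bigotimes_c\Cal K_c)^\vee$ on $\varpi\neq 0$
is a direct sum of complexes of the form
\begin{equation}\label{summand}
\Cal N^\vee|_X\otimes\Cal L_\psi\Bigl(\sum_{c\ \text{of type 2}}\varphi_c\,\varpi^{-N/\nu_c}\Bigr),
\qquad\alpha_c\in\F^{B_c}.
\end{equation}
By Lemma \ref{stalk}, it is enough to show that $\Psi$ of each of them is a direct summand of $\Psi(Y,\Cal N^\vee)$.
If all $\alpha_c$ are zero, this follows from Proposition \ref{nearby} (1).

Otherwise, let $\nu$ be the minimum of $\nu_c$ over the $c$ with $\alpha_c\neq 0$, and let $I$ be the set
of those $c$ which attain it. We write $N/\nu=pl$ with an integer $l\geq 1$. The phase in (\ref{summand}) is
$\varphi/\varpi^{pl}$, where $\varphi\in B$ and
$$
\varphi\equiv\sum_{c\in I}\varphi_c\pmod\varpi.
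$$
By (\ref{differential}) and Proposition \ref{choice of H} (2), the form $d\varphi$ is not zero on $V(-E)$.
This is the tangent space of the fiber of $X\to Y$. Therefore the hypersurface
$$
\widetilde X=\{y^p-\varpi^{l(p-1)}y=\varphi\}\subset X\times\A^1
$$
is smooth over $Y$ at the unique point above the base point of $X$.
So $\Psi(\widetilde X,\Cal N^\vee|_{\widetilde X})=\Psi(Y,\Cal N^\vee)$.
The morphism $\widetilde X\to X$ is finite, and over $\varpi\neq 0$ it is the Artin--Schreier covering attached to
$\varphi/\varpi^{pl}$. Hence $\Psi$ of (\ref{summand}) is a direct summand of
$\Psi(\widetilde X,\Cal N^\vee|_{\widetilde X})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vanishing}]
For $i<s$, Lemma \ref{stalks on T} gives $H^i(T,\Cal G)=0$, and Lemma \ref{restriction} gives $H^i(Z,\Cal G)=0$.
The latter group is dual to $H_c^{2h-i}(Z^\circ,\Cal L)$.
\end{proof}

\subsection{Counting primes}
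From now on, polynomials have coefficients in $\F_q$, and divisors $d_i$ are monic. We set
$$
S(r)=\sum_{\deg g<h}\ \prod_{i=1}^k\ \sum_{\substack{d_i\mid a_i+Mg\\ \deg d_i=r_i}}\mu(d_i),
\qquad \Delta=q^{h-h/(180k)+1}.
$$

\begin{proposition}\label{counting}
\begin{enumerate}
\item If $\max_ir_i\geq h/k$, then $|S(r)|\leq 3\cdot 2^{16kn}\Delta$.
\item If $q\geq 2^{8000k^2}$, then $|n^k\pi(a,M,h)-\mathfrak Sq^h|\leq 2^{20kn}\Delta$.
\end{enumerate}
\end{proposition}

This proposition implies Theorem \ref{main}. Indeed, the M\"obius sum there is $S(n,\dots,n)$.
The hypotheses on $q$ and $h$ give $2^{20kn}\leq q^{h/(400k)}$, and $1/180-1/400>1/400$.

\begin{proof}
(1) Let $S_m$ be the sum $S(r)$ formed over $\F_{q^m}$. By the trace formula for $(Z^\circ,\Cal L)$,
we can write $S_m=\sum_\kappa n_\kappa\kappa^m$ with distinct nonzero complex numbers $\kappa$ and nonzero integers
$n_\kappa$. Such an expression is unique. By Theorem \ref{vanishing} and Proposition \ref{weights} (1),
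we have $|\kappa|\leq q^{h-s/2}\leq\Delta$.

To bound $\sum|n_\kappa|$, we use another expression of $S_m$. For a monic $d$ of degree $l\geq 1$, the Ramanujan sum is
$$
\mu(d)=\sum_{\deg u<l,\ (u,d)=1}\psi\bigl(\operatorname{Tr}(\text{the coefficient of $t^{l-1}$ in $u$})\bigr).
$$
Thus $S_m$ is an exponential sum with a linear phase on the variety
$$
d_id_i^*=a_i+Mg,\qquad u_iu_i^*=1+d_iy_i\qquad(1\leq i\leq k).
$$
Here $d_i^*$ has degree $n-r_i$ and the leading coefficient of $a_i$, the degrees of $u_i,u_i^*$ are less than $r_i$,
and $\deg y_i<r_i-1$. The second equation is omitted if $r_i=0$.
There are at most $5kn$ variables and $3kn$ equations, all of degree $\leq 2$.
By Proposition \ref{weights} (2), we get $\sum|n_\kappa|\leq 3\cdot 4^{8kn}$.

(2) Let $\Lambda(f)=-\sum_{d\mid f}\mu(d)\deg d$ be the von Mangoldt function. Then
\begin{equation}\label{expansion}
\sum_{\deg g<h}\prod_i\Lambda(a_i+Mg)=(-1)^k\sum_rr_1\cdots r_k\,S(r).
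\end{equation}
By (1), the terms with $|r|>h$ contribute at most $3\cdot 2^{18kn}\Delta$.

For $|r|\leq h$, the conditions $d_i\mid a_i+Mg$ are congruences on $g$ to a modulus of degree $\leq h$.
So $S(r)=q^hC_r$, where the numbers $C_r$ are defined for all $r\in\mathbf Z_{\geq 0}^k$ by
$$
C(\xi)=\sum_rC_r\,\xi_1^{r_1}\cdots\xi_k^{r_k}
=\prod_P\ \frac1{|P|}\sum_{g\bmod P}\ \prod_{i:\,P\mid a_i+Mg}(1-\xi_i^{\deg P}).
$$
We divide the factor at $P$ by $\prod_i(1-\xi_i^{\deg P}/|P|)$ and call the quotient $G_P$. Then
$$
C=(1-\xi_1)\cdots(1-\xi_k)\,G,\qquad G=\prod_PG_P .
$$
Let $R=q^{1/(4k)}$ and $|\xi_i|\leq R$. If $P$ does not divide $M\prod_{i<i'}(a_i-a_{i'})$, then the factor of $C$
at $P$ is $1-\sum_i\xi_i^{\deg P}/|P|$, so $|G_P-1|\leq|P|^{-5/4}$. There are at most $k^2n$ other primes.
For them the factor of $C$ differs from $1$ by at most $k2^k|P|^{-3/4}$, so $|G_P|\leq 1+q^{-1/2}$.
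Hence $G$ converges on this polydisc, with $|G|\leq 2^{n+1}$. Cauchy's estimate gives
$$
|C_r|\leq 2^{n+k+1}q^{1/4}R^{-|r|}.
$$
Differentiating once in each variable at $\xi=(1,\dots,1)$, we obtain
$$
(-1)^k\sum_rr_1\cdots r_k\,C_r=G(1,\dots,1)=\mathfrak S.
$$
There are at most $2^{l+k}$ indices $r$ with $|r|=l$, and they satisfy $r_1\cdots r_k\leq 2^l$.
So the part $|r|>h$ of this series is at most $2^{n+2k+1}q^{1/4}(4/R)^h$ in absolute value.
Therefore the terms with $|r|\leq h$ in (\ref{expansion}) contribute $\mathfrak Sq^h$, with an error of at most
$2^{6kn}\Delta$.

It remains to remove the proper prime powers. We fix $i$ and a prime number $l\mid n$, and let $A$ be the leading
coefficient of $a_i$. Consider the variety of monic $y$ of degree $n/l$ with $Ay^l\in a_i+MV$.
On it, $Ay^l$ agrees along $\m$ with the invertible section $a_i$.
If $l\neq p$, the restriction of $y$ to $\m$ takes finitely many values.
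If $l=p$, its restriction to $\lceil\m/p\rceil$ is determined.
In both cases the dimension is at most
$$
n/l+1-(\deg\m)/l\leq h/2+1 .
$$
The variety is defined by equations of degree $\leq l$ in $n/l$ variables, so its total degree is at most
$l^{n/l}\leq 2^n$. It has therefore at most $2^nq^{h/2+1}$ rational points.
Summing over $i$ and $l$, we see that the left hand side of (\ref{expansion}) differs from $n^k\pi(a,M,h)$ by at most
$$
kn^{k+1}2^nq^{h/2+1}\leq 2^{4kn}\Delta.
$$
The sum of the three errors is at most $2^{20kn}\Delta$.
\end{proof}

\end{document}
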